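# Zero products of Toeplitz operators on Bergman and Fock spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a negative answer to the zero-product problem for Toeplitz operators on the Bergman space of the unit disk. On the Bergman space of every bounded domain in $\mathbb C^n$, and on the Fock space in every dimension, there are nonzero real, smooth, compactly supported symbols $f,g$ with $T_fT_g=0$. On the disk and on the Fock space, the symbols of zero divisors are uniformly dense among continuous functions vanishing at infinity. The construction also disproves the Louhichi–Rao conjecture on commuting Toeplitz operators.

## 1. Introduction

Let $\Omega\subset\mathbb C^n$ be a domain and $w>0$ a smooth weight on $\Omega$. Let $H$ be the space of holomorphic functions in $L^2(\Omega,w\,dV)$, with norm $\|\cdot\|$. We assume that
$$\|z^\alpha\|\le \exp\big(C(1+|\alpha|^2)\big)\qquad\text{for all multi-indices }\alpha .\tag{1}$$
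This covers the Bergman space of every bounded domain, with any smooth integrable weight, and the Fock space, where $\Omega=\mathbb C^n$ and $w=\pi^{-n}e^{-|z|^2}$. The Toeplitz operator with bounded symbol $f$ is defined by
$$\langle T_fh,k\rangle=\int fh\bar k\,w\,dV .$$

The *zero-product problem* asks whether $T_fT_g=0$, with $f$ and $g$ bounded, forces $f=0$ or $g=0$ almost everywhere.

### Previous results

On the Hardy space of the circle the answer is yes. Brown and Halmos [6] proved this for two factors, and Aleman and Vukotić [4] for any number of factors.

On the Bergman space of the disk, where the problem is stated in [1], the known results are affirmative and require special symbols. Ahern and Čučković treated two harmonic symbols [2], and the case of one radial symbol [3]. On the ball, Le [10] treated products in which all symbols but one are radial. Choe and Koo [8] and Wang and Zhao [15] treated harmonic symbols with boundary regularity. The general problem is recorded as open, even for the disk, in [13] and [15].

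On the Fock space, Cao, Li, Shen, Wick and Yan [7] identified the algebra of singular integral operators of convolution type with $L^\infty(\mathbb R^n)$, and observed that it therefore has zero divisors. Toeplitz operators have no such commutative model. Bauer and Le [5] proved the affirmative answer when one symbol is radial, and found a zero product of three factors. Qin [13] recently found a zero product of two factors with Schwartz symbols when $n\ge2$. For $n=1$ his examples use an unbounded symbol, and he leaves the bounded case open.

### New results

**Theorem 1.** *Assume (1). Let $\Delta\subset\Omega$ be a polydisk, let $u\in C_c^\infty(\Delta)$, and let $\eta>0$, $\ell\in\mathbb N$, $\beta\ge1$. There are $f,g\in C_c^\infty(\Delta)$, with $g$ real and not identically zero, such that*
$$T_fT_g=T_gT_f=0\qquad\text{and}\qquad \|f-u\|_{C^\ell}<\eta .$$
*If $u$ is real, then $f$ can be taken real. Moreover, the singular values of $T_f$ satisfy $s_\nu(T_f)\le \exp(-\nu^\beta)$ for infinitely many $\nu$.*

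A nonzero continuous symbol of compact support gives a nonzero operator, by the Stone–Weierstrass theorem. So the zero-product problem has a negative answer on all these spaces, even for compact self-adjoint operators. On the disk, the polydisk and the Fock space, the symbols of zero divisors are uniformly dense in $C_0(\Omega)$.

The last assertion of Theorem 1 contrasts with a theorem of Rozenblum [14]. For compactly supported *radial* symbols, changes of sign cannot make the eigenvalues decay essentially faster.

Louhichi and Rao [11] conjectured that two Toeplitz operators on the Bergman space of the disk must commute if both commute with a third, nonscalar one. This is also false.

**Corollary 2.** *Assume (1). There are real symbols $f_1,f_2,g\in C_c^\infty(\Omega)$ such that $T_g$ is nonscalar and commutes with $T_{f_1}$ and $T_{f_2}$, but $T_{f_1}T_{f_2}\ne T_{f_2}T_{f_1}$.*

*Proof.* For distinct nearby points $a,b\in\Delta$, the reproducing kernels $K_a,K_b$ are neither parallel nor orthogonal. Hence $K_a\otimes K_a+iK_b\otimes K_b$ is not normal. Approximating point masses by bump functions gives $u\in C_c^\infty(\Delta)$ such that $T_u$ is not normal.

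Apply Theorem 1 with $\eta$ so small that $T_f$ is not normal. Taking adjoints gives $T_{\bar f}T_g=T_gT_{\bar f}=0$. The operator $T_g$ is compact and nonzero, so it is nonscalar. Take $f_1=\operatorname{Re}f$ and $f_2=\operatorname{Im}f$. ∎

### The idea

By Luecking's theorem [12], a nonzero bounded symbol on the disk never gives an operator of finite rank. It can, however, come extremely close.

Let $q(z)=(z/\rho)^m$ with $m$ large. The function $e^{q-\bar q}$ is nearly $1$ inside the circle $|z|=\rho$ and oscillates rapidly outside it. After a cutoff in the oscillating region, its Toeplitz form almost annihilates the range of $\partial+q'$. In the polynomials, this range has codimension $m-1$. We use this to perturb a symbol so that its operator is extraordinarily close to one of controlled rank. Differential operators let us do so while the symbol continues to almost annihilate a prescribed finite-dimensional space.

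We apply this step alternately to two symbols. Each time, we prescribe the approximate range of the other operator. In the limit the two ranges are orthogonal.

Reduction modulo $\partial+q'$ is the classical twisted de Rham reduction for exponential integrals. The zero count in Section 6 is the standard one for Angelesco systems. The proof uses only textbook results.

## 2. Notation and the inductive step

Affine changes of coordinates preserve (1), so we may assume that $\Delta$ is the unit polydisk. Write $\Delta_t=\{z:|z_i|<t\text{ for all }i\}$. Fix radii
$$0<R_0<R_1<R_2<R_3<R_4<R_5<1\qquad\text{with }\operatorname{supp}u\subset\Delta_{R_0}.$$
All our symbols will be supported in $\overline\Delta_{R_1}$. For a power series $F=\sum F_\alpha z^\alpha$ put $|F|_t=\sum|F_\alpha|t^{|\alpha|}$. This norm is submultiplicative, and
$$|F|_{R_3}\le C\sup_{\Delta_{R_4}}|F|,\qquad \sup_{\Delta_{R_5}}|h|\le C\|h\|\quad(h\in H).$$

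Integrals are taken with respect to $dV$. We write $\partial_i=\partial/\partial z_i$, and $d^\ell$ stands for any real partial derivative of order $\ell$.

We use standard facts about the Gevrey class defined by $|d^\ell\varphi|\le C^{\ell+1}\ell!^2$ [9, §1.3 and §8.4]. It contains cutoff functions. It is stable, with uniform bounds, under products and under composition with bounded holomorphic maps (on smaller domains).

**Definitions.**

* $\mathcal G(\Lambda,r)$ is the set of smooth $f$ supported in $\overline\Delta_r$ such that $|d^\ell f|\le e^\Lambda\Lambda^\ell\,\ell!^2$ for all $\ell\ge0$.
* A subspace $N\subset H$ is *$D$-regular* if $\dim N\le D$ and $\|h\|\le e^D\sup_{\Delta_{R_4}}|h|$ for all $h\in N$.
* A function $f$ supported in $\overline\Delta_r$ is *$(\Lambda,r)$-negligible* on a subspace of $H$ if
$$\Big|\int fh\bar k\Big|+\Big|\int\bar fh\bar k\Big|\le \exp(-\Lambda^{1/6})\,\|h\|\sup_{\Delta_r}|k|$$
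for all $h$ in that subspace and all $k$ holomorphic near $\overline\Delta_r$.

**Proposition 3.** *For every sufficiently large integer $\gamma$, the following holds for all sufficiently large integers $D$. Put $\Lambda=D^\gamma$, and let $L$ be an integer with $\Lambda^\gamma\le L\le e^\Lambda$. Let $r\ge R_0$ satisfy $r':=r+3/D\le R_1$.*

*Suppose that $N$ is $D$-regular and that $f\in\mathcal G(\Lambda,r)$ is $(\Lambda,r)$-negligible on $N$. Then there are $f'\in\mathcal G(L^2,r')$ and a $\Lambda^\gamma$-regular space $N'$ such that:*

1. *$\|f'-f\|_{C^D}\le e^{-D}$;*
2. *$N'\perp N$;*
3. *$f'$ is $(L^2,r')$-negligible on $N'^\perp$.*

The essential point is that the regularity of $N'$ does not depend on $L$, while the accuracy in assertion 3 improves with $L$.

## 3. Proof of Theorem 1 from Proposition 3

For $v$ supported in $\overline\Delta_{R_1}$ put $A_v=T_{v/w}$. Then
$$\langle A_vh,k\rangle=\int vh\bar k,\qquad A_v^*=A_{\bar v},\qquad \|A_v\|\le C\|v\|_\infty .$$

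Fix a large even $\gamma>\max(6,\beta)$. For a large integer $D_0$, define
$$D_{j+1}=D_j^{\gamma^2},\qquad\Lambda_j=D_j^\gamma,\qquad L_j=\Lambda_j^{\gamma^4/2},\qquad r_0=r_1=R_0,\qquad r_{j+2}=r_j+3/D_j .$$
Then $\Lambda_j^\gamma=D_{j+1}$ and $L_j^2=\Lambda_{j+2}$. If $D_0$ is large, then $\Lambda_j^\gamma\le L_j\le e^{\Lambda_j}$ and $r_j\le R_1$ for all $j$.

**Initial symbols.** By mollification, choose a Gevrey function $f_0$ supported in $\overline\Delta_{R_0}$ with $\|f_0/w-u\|_{C^\ell}<\eta/2$. Choose a real Gevrey function $\varphi$ supported in $\overline\Delta_{R_0}$ with $\varphi(0)=1$. Put
$$f_1=\varphi\cos(\Lambda_1\operatorname{Re}z_1/2),\qquad N_1=\{0\}.$$
For large $D_0$ we have $f_0\in\mathcal G(\Lambda_0,r_0)$ and $f_1\in\mathcal G(\Lambda_1,r_1)$. Since $\partial_1\bar k=0$, integrating by parts $j$ times with $\partial_1$ gives
$$\Big|\int f_1h\bar k\Big|\le C\,(Cj^2/\Lambda_1)^j\,\|h\|\sup_{\Delta_{R_0}}|k| .$$
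Taking $j$ to be about a small multiple of $\sqrt{\Lambda_1}$ shows that $f_1$ is $(\Lambda_1,r_1)$-negligible on $H=N_1^\perp$. Trivially, $f_0$ is negligible on $N_1$.

**Induction.** For $j=0,1,2,\dots$, apply Proposition 3 to $f_j$ and $N_{j+1}$, with parameters $D_j,L_j,r_j$. Call the output $f_{j+2}$ and $N_{j+2}$. Then:

* $f_{j+2}\in\mathcal G(\Lambda_{j+2},r_{j+2})$ is $(\Lambda_{j+2},r_{j+2})$-negligible on $N_{j+2}^\perp$;
* $N_{j+2}$ is $D_{j+1}$-regular;
* $N_{j+2}\subset N_{j+1}^\perp$, so $f_{j+1}$ is $(\Lambda_{j+1},r_{j+1})$-negligible on $N_{j+2}$.

The last two facts allow the next application of the proposition.

**The limit.** Since $\|f_{j+2}-f_j\|_{C^{D_j}}\le e^{-D_j}$, the limits $F=\lim f_{2j}$ and $G=\lim f_{2j+1}$ exist in $C^\infty$. They are supported in $\overline\Delta_{R_1}$. For large $D_0$ we have $\|F/w-u\|_{C^\ell}<\eta$ and $\operatorname{Re}G(0)>1/2$.

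Let $P_j$ be the orthogonal projection onto $N_j$. Negligibility controls both $A_{f_j}(I-P_j)$ and $A_{f_j}^*(I-P_j)$. Therefore, for $j\ge1$,
$$\|A_{f_j}-P_jA_{f_j}P_j\|\le C\exp(-\Lambda_j^{1/6})\le Ce^{-D_j},\qquad P_jP_{j+1}=0 .$$
Letting $j\to\infty$, we find that each of $A_F,A_F^*$ has zero product, in either order, with each of $A_G,A_G^*$. Take $g=\operatorname{Re}G/w$. Take $f=F/w$, or $f=\operatorname{Re}F/w$ if $u$ is real.

Finally, for even $j\ge2$, the operator $T_f$ lies within $C\exp(-D_{j-1}^{\gamma^2})$ of an operator of rank at most $D_{j-1}$. This gives the assertion about singular values. ∎

### Conventions for the proof of Proposition 3

From now on we assume the hypotheses of Proposition 3 and put $\delta=1/D$. The positive constants $C,c$ may change from line to line. They depend only on $H$ and the radii $R_i$. In particular, **they do not depend on $\gamma$, $D$, $L$, $r$, $N$ or $f$**. We take $\gamma$ large in terms of these finitely many constants, and then take $D$ large.

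A number is *tame* if its modulus is at most $\exp(\Lambda^C)$. A smooth function $v$ is *tame* if
$$|d^\ell v|\le\exp(\Lambda^C)\,\Lambda^{C\ell}\,\ell!^2\qquad\text{for all }\ell\ge0 .$$
Sums and products of $\Lambda^C$ uniformly tame numbers are tame. Note that $L$ itself is tame.

## 4. Expressing the symbol through annihilators of $N$

For a differential operator $X=\sum c_\alpha\partial^\alpha$ with holomorphic coefficients, write
$$X^tv=\sum(-\partial)^\alpha(c_\alpha v),\qquad \bar X^tv=\sum(-\bar\partial)^\alpha(\bar c_\alpha v).$$
Every operator of the first kind commutes with every operator of the second kind. Let $(h_j)$ be an orthonormal basis of $N$. It is empty if $N=\{0\}$.

**Lemma 4.** *There are differential operators $Q_j=\sum c_{j\alpha}\partial^\alpha$ of order at most $CD$, with holomorphic coefficients bounded by $e^{CD}$ on $\Delta_{R_4}$, such that $Q_jh_l$ is the constant function $\delta_{jl}$.*

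*Proof.* Choose a bounded convex open neighborhood $U\subset\mathbb C$ of $[0,1]$ such that $z+\tau(\zeta-z)\in\Delta_{R_5}$ whenever $\tau\in U$ and $z,\zeta\in\overline\Delta_{R_4}$. Let $\sigma$ map the unit disk conformally onto $U$, with $\sigma(0)=0$ and $\sigma(\theta)=1$ for some $0<\theta<1$.

For $\phi\in H^\infty(U)$, let $S_K\phi$ be the value at $\theta$ of the Taylor polynomial of degree $K-1$ of $\phi\circ\sigma$. Then
$$|S_K\phi-\phi(1)|\le C\theta^K\sup_U|\phi|,\qquad S_K\phi=\sum_{\ell<K}s_\ell\,\frac{\phi^{(\ell)}(0)}{\ell!}.$$
Testing with $\phi=\tau^\ell$ gives $|s_\ell|\le C^K$. Now take $\phi(\tau)=h(z+\tau(\zeta-z))$ with $h\in H$. The polynomial
$$J_zh(\zeta)=\sum_{|\alpha|<K}s_{|\alpha|}\,\partial^\alpha h(z)\frac{(\zeta-z)^\alpha}{\alpha!}$$
satisfies $|J_zh(\zeta)-h(\zeta)|\le C\theta^K\|h\|$ for $z,\zeta\in\overline\Delta_{R_4}$.

By regularity and the Hahn–Banach theorem, there are functionals $\mu_j$ on $C(\overline\Delta_{R_4})$, of norm at most $e^D$, with $\mu_j(h_l)=\delta_{jl}$. Put $\widetilde Q_jh(z)=\mu_j(J_zh)$. This is a differential operator of order less than $K$. Its coefficients are polynomials in $z$, bounded by $e^DC^K$ on $\Delta_{R_4}$.

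If $K$ is a sufficiently large fixed multiple of $D$, the holomorphic matrix $\Gamma(z)=(\widetilde Q_jh_l(z))_{j,l}$ satisfies
$$\|\Gamma(z)-I\|\le CDe^D\theta^K\le1/2 .$$
Take $Q_j=\sum_l(\Gamma^{-1})_{jl}\widetilde Q_l$. ∎

For $v$ supported in $\overline\Delta_r$, put
$$\mu^+(v)=\sup_k\Big|\int v\bar k\Big|,\qquad \mu^-(v)=\sup_k\Big|\int vk\Big|,\qquad\mu^0=\mu^++\mu^- .$$
Here $k$ ranges over functions holomorphic near $\overline\Delta_r$ with $|k|\le1$ on $\Delta_r$.

**Lemma 5.** *A tame function $v$ supported in $\overline\Delta_r$ has three decompositions*
$$v=\sum_i\partial_iv_i+\epsilon^+,\qquad v=\sum_i\bar\partial_iv_i'+\epsilon^-,\qquad v=\sum_{i,l}\partial_i\bar\partial_lv_{il}+\epsilon^0 .$$
*All the functions are supported in $\overline\Delta_{r+\delta}$. The functions $v_i,v_i',v_{il}$ are tame, and*
$$\|\epsilon^*\|_{C^\ell}\le(CD)^{\ell+3n}\,\ell!^2\,\mu^*(v),\qquad *\in\{+,-,0\}.$$

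*Proof.* First let $n=1$. Choose a cutoff $\kappa$ equal to $1$ on $|z|\le r+\delta/2$ and supported in $|z|\le r+\delta$, with $|d^\ell\kappa|\le C(CD)^\ell\ell!^2$. Let $U=\pi^{-1}\log|\cdot|^2*v$, so that $v=\partial\bar\partial U$. For $|z|>r$ we have $U=\pi^{-1}\log|z|^2\int v+U_1+U_2$, where
$$U_1(z)=\frac1\pi\int v(\zeta)\log(1-\zeta/z),\qquad U_2(z)=\frac1\pi\int v(\zeta)\log(1-\bar\zeta/\bar z).$$
The function $U_1$ is holomorphic and $U_2$ is antiholomorphic. With $\omega=\pi^{-1}\partial\bar\partial\big((1-\kappa)\log|z|^2\big)$, we obtain
$$v=\underbrace{\partial\bar\partial(\kappa U)}_{\rm I}\ +\ \underbrace{\omega\int v}_{\rm II}\ -\ \underbrace{\partial(U_1\bar\partial\kappa)}_{\rm III}\ -\ \underbrace{\bar\partial(U_2\,\partial\kappa)}_{\rm IV}.\tag{2}$$

The function $\kappa U$ is tame, because convolution commutes with derivatives. The kernels $\omega(z)$, $\bar\partial\kappa(z)\log(1-\zeta/z)$ and $\partial\kappa(z)\log(1-\bar\zeta/\bar z)$ are supported in $r+\delta/2\le|z|\le r+\delta$. Their derivatives of order $\ell$ in $z$ are at most $(CD)^{\ell+2}\ell!^2$, uniformly for $|\zeta|\le r$. So all the operations in (2) preserve tameness, also in the presence of parameters.

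For general $n$, apply (2) in each variable. This gives $4^n$ terms, each with one factor per variable.

* A term with a factor I or III is $\partial_i$ of a tame function, for some $i$.
* A term with a factor I or IV is $\bar\partial_i$ of a tame function, for some $i$.
* A term with a factor I, or with both a factor III and a factor IV, is $\partial_i\bar\partial_l$ of a tame function, for some $i,l$.

A term built only from II and IV integrates $v$ against a kernel antiholomorphic in $\zeta$. Its $C^\ell$ norm is therefore at most $(CD)^{\ell+3n}\ell!^2\mu^+(v)$. A term built only from II and III obeys the same bound with $\mu^-(v)$. Grouping the terms gives the three decompositions. ∎

Let $\Pi=\sum_jh_jQ_j$. Let $\mathcal X$ be the family consisting of $1-\Pi$ and all the operators $\partial_iQ_j$. It has at most $1+nD$ members. Each has order at most $CD$ and holomorphic coefficients on $\Delta_{R_4}$. These coefficients are bounded by $e^{CD}$ on $\Delta_{R_*}$, where $R_*=(R_3+R_4)/2$. By Lemma 4,
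$$Xh=0\qquad(X\in\mathcal X,\ h\in N).\tag{3}$$

**Lemma 6.** *There are tame functions $\psi_{XY}$, supported in $\overline\Delta_{r+\delta}$, such that*
$$\Big\|f-\sum_{X,Y\in\mathcal X}X^t\bar Y^t\psi_{XY}\Big\|_{C^D}\le \tfrac13e^{-D}.$$

*Proof.* Expand $1=\big((1-\Pi)^t+\Pi^t\big)\big((1-\bar\Pi)^t+\bar\Pi^t\big)$ to get
$$f=(1-\Pi)^t(1-\bar\Pi)^tf+\sum_j(1-\bar\Pi)^tQ_j^t(h_jf)+\sum_j(1-\Pi)^t\bar Q_j^t(\bar h_jf)+\sum_{j,l}Q_j^t\bar Q_l^t(h_j\bar h_lf).$$
The functions $h_jf$, $\bar h_jf$ and $h_j\bar h_lf$ are tame. Apply to them the first, second and third decomposition of Lemma 5, respectively. Since $Q_j^t\partial_i=-(\partial_iQ_j)^t$, the main terms have the required form.

By negligibility, each of $\mu^+(h_jf)$, $\mu^-(\bar h_jf)$ and $\mu^0(h_j\bar h_lf)$ is at most $C\exp(-\Lambda^{1/6})$. The remainders are acted on by operators of order at most $CD$, with coefficients bounded by $e^{CD}$ on $\Delta_{R_*}$. Their total contribution in $C^D$ is thus at most $\exp(D^C-\Lambda^{1/6})$. This is at most $e^{-D}/3$ when $\gamma$ is large. ∎

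## 5. An oscillating cutoff of almost finite rank

Let $m$ be an integer with $\Lambda^3\le m\le L$. The constants in this section do not depend on $m$. Fix a real Gevrey function $\chi$ on $\mathbb C$, equal to $1$ on $|Z|\le1$ and supported in $|Z|\le2$. Define
$$\rho=r+2\delta,\qquad Z_i=(z_i/\rho)^m,\qquad q=\sum_iZ_i,\qquad E=e^{q-\bar q},$$
$$\chi_L=\prod_i\chi(Z_i/L),\qquad\Phi^\pm=\chi_LE^{\pm1},\qquad\nabla_i^\pm=\partial_i\pm\partial_iq .$$
Thus $|E|=1$ and $\Phi^-=\overline{\Phi^+}$. Since $L\le e^\Lambda$ and $m\ge\Lambda^3$, we have $\rho(3L)^{1/m}<r'$. In particular, $\chi_L$ is supported in $\Delta_{r'}$.

For $z\in\operatorname{supp}\chi_L$, the holomorphic functions
$$\zeta\mapsto Z_i(z+\zeta/m)/L\qquad\text{and}\qquad\zeta\mapsto q\big(z+\zeta/(mL)\big)-q(z)$$
are bounded by $C$ on the unit polydisk. It follows that, on $\operatorname{supp}\chi_L$,
$$|d^\ell\chi_L|+|d^\ell E|+|d^\ell\Phi^\pm|\le C(CmL)^\ell\,\ell!^2 .\tag{4}$$

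Let $\mathcal P$ be the space of polynomials of degree at most $m-2$ in each variable. Write $(x)_j=x(x+1)\cdots(x+j-1)$.

**Lemma 7.** *There are linear maps $\lambda^\pm$, from the holomorphic functions on $\Delta_{R_4}$ to $\mathcal P$, with the following properties.*

(a) $|\lambda^\pm F|_{R_2}\le2^n|F|_{R_2}$.

(b) $|\lambda^\pm(\nabla_i^\pm F)|_{R_2}\le C^me^{-cL}|F|_{R_3}$.

(c) *If $z^s\in\mathcal P$ and $|s|+jm\le L$, then $\lambda^\pm(z^sZ_1^j)=(\mp1)^j(x)_j\,z^s$, where $x=(s_1+1)/m$.*

(d) *For $k$ holomorphic near $\overline\Delta_{r'}$,*
$$\Big|\int\Phi^\pm F\bar k\Big|\le C\Big(|\lambda^\pm F|_{R_2}+me^{-c\sqrt L}|F|_{R_3}\Big)\sup_{\Delta_{r'}}|k| .$$

*Proof.* **Division.** Start with one variable. For a polynomial $G$, write $G=G_0+q'SG$ with $\deg G_0\le m-2$. Thus $Sz^j=(\rho^m/m)z^{j-m+1}$ for $j\ge m-1$, and $Sz^j=0$ otherwise.

The operator $\partial S$ lowers degrees, so $1\pm\partial S$ is invertible on polynomials. If $G=(1\pm\partial S)^{-1}F$, then
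$$F=G_0\pm\nabla^\pm(SG).$$
The remainder $G_0$ modulo the range of $\nabla^\pm$ is unique, because $\nabla^\pm$ raises the degree of every nonzero polynomial by $m-1$.

On polynomials of degree at most $2L$, with the norm $|\cdot|_{R_2}$, we have
$$\|S\|\le1,\qquad\|\partial S\|\le\frac{2L}m\Big(\frac{R_1}{R_2}\Big)^m\le\frac12 .$$

Now divide successively in each variable. Operators in different variables commute, so we obtain projections $\operatorname{rem}^\pm$ of the polynomials onto $\mathcal P$ which annihilate the range of every $\nabla_i^\pm$. If $\deg F\le2L$, then
$$F=\operatorname{rem}^\pm F+\sum_i\nabla_i^\pm v_i,\qquad|\operatorname{rem}^\pm F|_{R_2}\le2^n|F|_{R_2},\qquad|v_i|_{R_2}\le2^n|F|_{R_2},\tag{5}$$
with polynomials $v_i$.

Define $\lambda^\pm F=\operatorname{rem}^\pm(F_{\le L})$, where $F_{\le L}$ is the Taylor polynomial of total degree $L$. Then (a) follows from (5).

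**Proof of (b).** The polynomial $(\nabla_i^\pm F)_{\le L}-\nabla_i^\pm(F_{\le L})$ has degree at most $2L$. It involves only Taylor coefficients of $F$ of degree between $L-m$ and $L+1$. So its norm is at most
$$(CL+C^m)(R_2/R_3)^{L-m}|F|_{R_3}.$$
Apply $\operatorname{rem}^\pm$, which annihilates $\nabla_i^\pm(F_{\le L})$.

**Proof of (c).** This follows by induction on $j$ from
$$\nabla_1^\pm(z_1z^sZ_1^j)=m\big((x+j)z^sZ_1^j\pm z^sZ_1^{j+1}\big).$$

**Proof of (d).** We have $|F-F_{\le L}|_{R_2}\le e^{-cL}|F|_{R_3}$. By (5), it suffices to estimate, for a polynomial $v$,
$$I:=\int\Phi^\pm(\nabla_i^\pm v)\bar k=\int\chi_L\,\partial_i(vE^{\pm1})\,\bar k=-\int(\partial_i\chi_L)\,vE^{\pm1}\bar k .$$
The last integrand is supported where $L\le|Z_i|\le2L$. There $Z_i$ is a local coordinate in place of $z_i$, and $\mathcal D:=(\partial_iq)^{-1}\partial_i$ is $\partial/\partial Z_i$.

Since $\partial_iE^{\pm1}=\pm(\partial_iq)E^{\pm1}$ and $\partial_i\bar k=0$, integrating by parts $j$ times gives
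$$|I|=\Big|\int(\partial_iq)\,\mathcal D^j(v\,\mathcal D\chi_L)\,E^{\pm1}\bar k\Big| .$$
Cauchy's estimate on disks of radius $L/2$ in the variable $Z_i$ gives $|\mathcal D^jv|\le j!\,(2/L)^j|v|_{R_2}$. Also $|\mathcal D^j\chi_L|\le C(C/L)^jj!^2$ and $|\partial_iq|\le CmL$. Hence
$$|I|\le Cm\,(Cj^2/L)^j\,|v|_{R_2}\sup_{\Delta_{r'}}|k| .$$
Taking $j$ to be about a small multiple of $\sqrt L$ proves (d). ∎

## 6. Proof of Proposition 3

### Step 1. Inserting the oscillation

Extend each $\psi_{XY}$ periodically from a fixed cube containing $\overline\Delta_1$ in its interior. By tameness, its Fourier coefficient at a frequency $\xi\neq0$ is at most $\exp(\Lambda^C)(\Lambda^C\ell^2/|\xi|)^\ell$ for every $\ell$. Optimizing in $\ell$ gives the bound $\exp(\Lambda^C-|\xi|^{1/2}/\Lambda^C)$.

Hence there are trigonometric polynomials $b_{XY}$, with tame coefficients and frequencies at most $\Lambda^C$, such that
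$$\|b_{XY}-\psi_{XY}\|_{C^\Lambda(\Delta_1)}\le\exp(-\Lambda^3).$$
Define
$$f^\sharp=\chi_L\sum_{X,Y}X^t\bar Y^t(b_{XY}E).$$
Since $\chi_L=1$ on the support of $\psi_{XY}$,
$$f^\sharp-\sum X^t\bar Y^t\psi_{XY}=\chi_L\sum X^t\bar Y^t\big((b_{XY}-\psi_{XY})E\big)+\sum X^t\bar Y^t\big(\psi_{XY}(E-1)\big).$$

We estimate both terms on the right in $C^D$. Only derivatives of order at most $CD\le\Lambda$ occur. By (4) and $m\le L\le e^\Lambda$, such derivatives of $E$ and $\chi_L$ are at most $\exp(\Lambda^2)$ on $\operatorname{supp}\chi_L$. So the first term has norm at most $\exp(C\Lambda^2-\Lambda^3)$.

On $\Delta_{r+3\delta/2}$ we have $|q|\le ne^{-cm/D}$. By Cauchy's estimates, the second term has norm at most $\exp(\Lambda^C-cm/D)$, where $C$ does not depend on $m$.

We now **fix $m$ to be a sufficiently large power of $\Lambda$**. Its exponent is independent of $\gamma$ and $L$, so $m\le L$ when $\gamma$ is large. Together with Lemma 6, this gives
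$$\|f^\sharp-f\|_{C^D}\le\tfrac23e^{-D}.\tag{6}$$

### Step 2. Separating the variables

Each term of $b_{XY}$ is a tame multiple of $e^{\zeta\cdot z}\,\overline{e^{-\zeta\cdot z}}$, where $\zeta\cdot z=\sum\zeta_iz_i$ and $|\zeta|\le\Lambda^C$. So it has the form $v^+\overline{v^-}$, with $v^\pm$ entire and $\sup_{\Delta_1}|v^\pm|$ tame. We have
$$X^t\bar Y^t\big(v^+\overline{v^-}E\big)=E\,a^+\overline{a^-},\qquad a^+=e^{-q}X^t(v^+e^q),\qquad a^-=e^{q}\,Y^t(v^-e^{-q}).$$
Therefore
$$f^\sharp=\Phi^+\sum_{\nu=1}^Ma_\nu^+\overline{a_\nu^-},\qquad M\le\Lambda^C,$$
with $a_\nu^\pm$ holomorphic on $\Delta_{R_4}$.

If $X=\sum c_\alpha\partial^\alpha$, then $a^+=\sum(-\nabla^+)^\alpha(c_\alpha v^+)$. The same formula, with $Y$, $\nabla^-$ and $v^-$, gives $a^-$. Apply Cauchy's estimates between the radii $R_*$ and $R_3$. Each of the at most $CD$ factors $\nabla_i^\pm$ costs at most $CD+C^m$. Thus the numbers $|a_\nu^\pm|_{R_3}$ are tame.

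Repeated use of $\nabla_i^\pm(Gh)=(\nabla_i^\pm G)h+G\,\partial_ih$ gives
$$a^+h=v^+Xh+\sum_i\nabla_i^+F_i^+,\qquad a^-h=v^-Yh+\sum_i\nabla_i^-F_i^- .$$
By the same estimates, $|F_i^\pm|_{R_3}\le\exp(\Lambda^C)\|h\|$. If $h\in N$, then $Xh=Yh=0$ by (3).

Let $\mathcal W=\mathcal P^{2M}$, with the Euclidean norm on coefficients. Its dimension $d$ is at most $\Lambda^C$. On $\mathcal P$, the Euclidean norm and $|\cdot|_{R_2}$ agree up to tame factors. Define
$$\Theta:H\to\mathcal W,\qquad\Theta h=\big(\lambda^+(a_\nu^+h),\ \lambda^-(a_\nu^-h)\big)_{\nu\le M}.$$
Let $P$ be the orthogonal projection onto $N$. Parts (a) and (b) of Lemma 7 give
$$\|\Theta\|\le\exp(\Lambda^C),\qquad\|\Theta P\|\le\exp(\Lambda^C-cL).\tag{7}$$

By Lemma 7(d), the symbol $f^\sharp$ is negligible on $\ker\Theta$. However, $(\ker\Theta)^\perp$ need not be regular, since $\Theta$ may have very small singular values. The next two steps remove them.

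### Step 3. A nondegenerate comparison map

Put $B=M+Dm^n$. Fix a sign, and consider polynomials $\tilde a=\sum_{i<B}\alpha_iZ_1^i$. The requirement
$$\lambda^\pm(\tilde ah)=0\qquad\text{for all }h\in N$$
imposes at most $Dm^n$ linear conditions on $(\alpha_i)\in\mathbb C^B$. So there are solutions $\tilde a_1^\pm,\dots,\tilde a_M^\pm$ with orthonormal coefficient vectors. Their norms $|\tilde a_\nu^\pm|_{R_3}$ are tame.

Define $\widetilde\Theta$ like $\Theta$, with $\tilde a_\nu^\pm$ in place of $a_\nu^\pm$. Then $\widetilde\Theta P=0$.

*Claim: $\widetilde\Theta$ has a right inverse $J:\mathcal W\to H$ of tame norm.*

Let $V$ be the span of the monomials $z^sZ_1^j$ with $z^s\in\mathcal P$ and $0\le j<2B$. Consider the map
$$V\to\mathcal P^{2B},\qquad h\mapsto\big(\lambda^+(Z_1^ih),\ \lambda^-(Z_1^ih)\big)_{0\le i<B}.\tag{8}$$
All degrees involved are at most $(n+3B)m$, which is at most $L$ when $\gamma$ is large. By Lemma 7(c), the map (8) is block diagonal in $s$. The block for $s$ is the real $2B\times2B$ matrix with entries
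$$(\mp1)^{i+j}(x)_{i+j},\qquad x=(s_1+1)/m ,$$
whose rows are indexed by $(\pm,i)$ and whose columns are indexed by $j$.

Suppose that a real vector $(p_j)$ lies in the kernel of this block, and let $p(t)=\sum p_jt^j$. Euler's integral for the gamma function gives
$$\int_0^\infty t^i\,p(t)\,t^{x-1}e^{-t}dt=\int_0^\infty t^i\,p(-t)\,t^{x-1}e^{-t}dt=0\qquad(0\le i<B).$$
If $p\ne0$, these relations force at least $B$ sign changes of $p$ on each open half-line. That is impossible, since $\deg p<2B$. So every block is invertible.

After multiplication by $m^{3B}$, each block has integer entries of tame size, and its determinant has modulus at least $1$. By Cramer's rule, its inverse has tame norm. By (1), the monomials spanning $V$ have tame norms in $H$. So the inverse of (8), as a map into $H$, has tame norm.

Finally, $\widetilde\Theta|_V$ is the map (8) followed by a coisometry $\mathcal P^{2B}\to\mathcal W$, because the coefficient vectors are orthonormal. This proves the claim.

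### Step 4. Definition of $f'$ and $N'$

For $0<t\le1$ put
$$a_{\nu,t}^\pm=a_\nu^\pm+t\tilde a_\nu^\pm,\qquad f^{(t)}=\Phi^+\sum_\nu a_{\nu,t}^+\overline{a_{\nu,t}^-},\qquad\Theta_t=\Theta+t\widetilde\Theta .$$
By (4), $\|f^{(t)}-f^\sharp\|_{C^D}\le t\exp(\Lambda^C)$. Choose $\tau>0$, with $1/\tau$ tame, so that this is at most $e^{-D}/3$ for all $t\le2\tau$.

The operator $\Theta J$ on $\mathcal W$ has at most $d$ eigenvalues. So we can fix $t\in[\tau,2\tau]$ such that $-t$ is at distance at least $\tau/(4d)$ from each of them. Then $\Theta_tJ=\Theta J+tI$ satisfies
$$|\det\Theta_tJ|\ge\Big(\frac\tau{4d}\Big)^d,\qquad\|(\Theta_tJ)^{-1}\|\le\frac{\|\Theta_tJ\|^{d-1}}{|\det\Theta_tJ|}\le\exp(\Lambda^C).$$
Thus $\Theta_t$ has a right inverse of tame norm.

By (7), $\|\Theta_tP\|=\|\Theta P\|\le\exp(\Lambda^C-cL)$. Since $L\ge\Lambda^\gamma$ and $\gamma$ is large, a Neumann series shows that
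$$\Theta':=\Theta_t(I-P)$$
also has a right inverse of tame norm. Define
$$f'=f^{(t)},\qquad N'=(\ker\Theta')^\perp .$$

### Step 5. Verification

*Approximation and orthogonality.* By (6) and the choice of $\tau$, we have $\|f'-f\|_{C^D}\le e^{-D}$. Since $N\subset\ker\Theta'$, we have $N'\perp N$.

*Regularity.* We have $\dim N'=d\le\Lambda^C$. A vector $h\in N'$ is the preimage of $\Theta'h$ of least norm, and $\Theta'h=\Theta_th$ because $h\perp N$. Hence, by Lemma 7(a),
$$\|h\|\le\exp(\Lambda^C)\,\|\Theta_th\|\le\exp(\Lambda^{C})\sup_{\Delta_{R_4}}|h| .$$
So $N'$ is $\Lambda^\gamma$-regular when $\gamma$ is large.

*Derivative bounds.* The function $f'$ is supported in $\overline\Delta_{r'}$. By (4) and Cauchy's estimates for $a_{\nu,t}^\pm$,
$$|d^\ell f'|\le\exp(\Lambda^C)(CmL)^\ell\,\ell!^2\le e^{L^2}L^{2\ell}\,\ell!^2 .$$
So $f'\in\mathcal G(L^2,r')$.

*Negligibility.* Let $h\in N'^\perp=\ker\Theta'$. Then $\Theta_th=\Theta_tPh$, and so
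$$|\lambda^\pm(a_{\nu,t}^\pm h)|_{R_2}\le\exp(\Lambda^C-cL)\|h\|$$
for both signs and all $\nu$. Moreover,
$$\int f'h\bar k=\sum_\nu\int\Phi^+(a_{\nu,t}^+h)\,\overline{a_{\nu,t}^-k},\qquad\int\overline{f'}h\bar k=\sum_\nu\int\Phi^-(a_{\nu,t}^-h)\,\overline{a_{\nu,t}^+k}.$$
Lemma 7(d) now gives
$$\Big|\int f'h\bar k\Big|+\Big|\int\overline{f'}h\bar k\Big|\le\exp\big(\Lambda^C-c\sqrt L\big)\,\|h\|\sup_{\Delta_{r'}}|k| .$$
Since $L\ge\Lambda^\gamma$ and $\gamma$ is large, the exponential is at most $\exp(-L^{1/3})$. Thus $f'$ is $(L^2,r')$-negligible on $N'^\perp$.

This proves Proposition 3, and with it Theorem 1. ∎
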